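\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{implemma}{Imported Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}[section]

\newcommand{\bv}[1]{\mathbf{#1}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\err}{err}

\title{Sublinear Time Spectrum Approximation\\ for Arbitrary Symmetric Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
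We show that the eigenvalue distribution of an arbitrary symmetric matrix $\A\in\R^{n\times n}$ can be approximated in sublinear time. From one random principal submatrix, and in time $\tilde O(n^{2-\Omega(\epsilon)})$, our algorithm estimates all $n$ eigenvalues with average error $\epsilon\|\A\|_2$. It needs no bound on the entries, no sampling oracle and no knowledge of $\|\A\|_2$. We prove that every algorithm, adaptive or not, must read $\tilde\Omega(n^{2-O(\epsilon)})$ entries. The time and query complexity of spectral density estimation are therefore both $n^{2-\Theta(\epsilon)}$.

For the finer error $\epsilon\|\A\|_F/\sqrt n$, with $\epsilon$ a small constant, we show that the query complexity is $n^2/\log^{\Theta(1)}n$. The lower bound holds already for the nuclear norm of the adjacency matrix of a graph. A quantum algorithm estimates that norm with $O(\sqrt n)$ queries, which gives a nearly quartic speedup for a classical graph parameter.

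We also give sublinear time entrywise approximations to polynomial functions of $\A$ applied to a vector. They apply to eigenvectors with residual $\epsilon\|\A\|_2$, given a starting vector that overlaps them, and to positive definite linear systems with condition number $\kappa$, where one coordinate of the solution costs $n^{2-\Theta(1/\sqrt\kappa)}$. The lower bounds rest on a martingale inequality that limits the gain from adaptivity at each degree of a likelihood ratio.
\end{abstract}

\tableofcontents
\clearpage

\section{Introduction}

The distribution of the eigenvalues, or \emph{spectral density}, is a basic summary of a large symmetric matrix \cite{LSY16}. It determines the nuclear norm, the log-determinant and every other spectral sum. Krylov methods approximate it to error $\epsilon\|\A\|_2$ in Wasserstein distance with $O(1/\epsilon)$ matrix-vector products when $n$ is large \cite{CTU21,BKM22}. Each product reads the whole matrix.

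A recent line of work asks what can be learned from $o(n^2)$ entries. A random principal submatrix of order $\tilde O(1/\epsilon^2)$ gives every eigenvalue to within $\epsilon n\max_{i,j}|\A_{ij}|$, or to within $\epsilon\|\A\|_F$ if rows are sampled by their squared norms \cite{BDDMR24,SW25,MWW26}. Bhattacharjee, Musco and Rutkowski \cite{BMR26}, whose paper is our starting point, extend these guarantees to eigenvectors; see also \cite{MW26}.

All of these algorithms recover at most $1/\epsilon^2$ \emph{outlying} eigenvalues and treat the remaining \emph{middle} eigenvalues as noise. As long as they read $o(n^2)$ entries, their error bound exceeds $\|\A\|_F/\sqrt n$, the root mean square of the eigenvalues. They therefore say nothing about a typical eigenvalue, and nothing at all about a well-conditioned matrix. To our knowledge, no sublinear time algorithm for the spectral density of a general symmetric matrix was known.

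\subsection{Our contributions}

We give such an algorithm and prove that it is essentially optimal. Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $\A$. The problem is the following.
\begin{center}
\emph{Given access to the entries of a symmetric $\A\in\R^{n\times n}$, output $\tilde\lambda_1\ge\dots\ge\tilde\lambda_n$\\[2pt] such that $\err(\tilde\lambda):=\frac1n\sum_{i=1}^n|\lambda_i-\tilde\lambda_i|$ is small.}
\end{center}
This error is the Wasserstein distance between the true and the estimated spectral densities. The average cannot be replaced by a maximum. If $\A$ has a single hidden pair of nonzero entries, a sublinear algorithm will miss two eigenvalues of magnitude $\|\A\|_2$.

\paragraph{Algorithmic approach.}
The spectral density of a small random submatrix need not resemble that of $\A$. However, if indices are kept with probability $t$, the expected $j$th spectral moment of the submatrix is a polynomial of degree at most $j$ in $t$. We estimate this polynomial at several small values of $t$ and extrapolate to $t=1$. Extrapolation magnifies errors greatly, but a spectral moment is an average over many eigenvalues, and its fluctuations are small enough to absorb the loss.

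\paragraph{Summary of Contributions.}
\begin{enumerate}
\item \textbf{Spectral density in sublinear time.} A uniformly random principal submatrix of order $n^{1-\Omega(\epsilon)}$ suffices for $\err\le\epsilon\|\A\|_2$, for every symmetric $\A$. The running time is nearly linear in the number of entries read (Theorem~\ref{thm:main}).

\item \textbf{A matching adaptive lower bound.} Any algorithm with this guarantee reads $\tilde\Omega(n^{2-O(\epsilon)})$ entries (Theorem~\ref{thm:lower}). For the $k$th spectral moment of a matrix with no large entries, we find the exact exponent, $2-4/k$ (Theorem~\ref{thm:moments}).

\item \textbf{Error at the scale of a typical eigenvalue.} Even $\err\le\epsilon\|\A\|_F/\sqrt n$ can be reached with $o(n^2)$ entries. Here the best possible saving is a power of $\log n$ (Theorem~\ref{thm:frob}). The lower bound applies to the \emph{energy} of a graph, that is, the nuclear norm of its adjacency matrix. It yields a nearly quartic quantum speedup in the plain adjacency matrix model (Corollary~\ref{cor:quantum}).

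\item \textbf{Eigenvectors and linear systems.} For a bounded polynomial $f$ of degree $k$, sampling $O(kn^{1-\gamma/k})$ columns gives every entry of $f(\A)\bv b$ to within about $n^{\gamma-1/2}$ (Theorem~\ref{thm:poly}). We apply this to eigenvectors with residual $\epsilon\|\A\|_2$ (Corollary~\ref{cor:eigvec}) and to linear systems, where we also prove a matching lower bound (Corollary~\ref{cor:linear}).
\end{enumerate}

\noindent\textbf{Comparison with Linear Sketches.}
The exponent $2-4/k$ also governs linear sketches for even Schatten norms \cite{LNW14,LW16}. A 2026 preprint of Yang \cite{Yang26}, which we cite from memory and do not use, places the sketching dimension of the nuclear norm at $n^2/\log^{\Theta(1)}n$. Theorems~\ref{thm:moments} and~\ref{thm:frob} are counterparts of those results for entry queries. Neither direction follows from them: a sketch may read every entry, and a lower bound for sketches does not cover adaptive queries.

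\subsection{Related Work}

Sublinear time spectral density estimation is known for normalized adjacency matrices of graphs, given access to random walks or adjacency lists \cite{CKSV18,BKM22,JKMSS24}. The closest algorithms to ours are those of Kong and Valiant \cite{KV17}, who recover the spectrum of a covariance matrix from a sublinear number of samples, and of Khetan and Oh \cite{KO19}, who estimate spectral moments from sampled entries and give guarantees for incoherent matrices. Both proceed through moments, as we do. Ameli et al.\ \cite{AHHM25} infer a spectral density from a principal submatrix under an asymptotic freeness assumption. Theorem~\ref{thm:main} shows that such inference is possible in the worst case. On the side of lower bounds, Balcan et al.\ \cite{BLWZ19} show that testing Schatten $p$-norms with $p<2$ in the bounded entry model takes $\Omega(n)$ non-adaptive queries. Andoni, Krauthgamer and Pogrow \cite{AKP19} study single coordinates of linear systems and give sublinear algorithms in the diagonally dominant case.

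Several of our tools have precedents. Extrapolation in the sampling rate was used by Bourgain and Tzafriri \cite{BT91} to bound norms of random submatrices; see also \cite{Tro08}. Algorithm~\ref{alg:poly} is an instance of the fast randomized iteration of Lim and Weare \cite{LW17}, recently applied to eigenvalues of sparse matrices in \cite{HMWW26}. Savings of the form $n^{-1/k}$ at degree $k$ also arise in classical simulations of quantum query algorithms \cite{AA15,BGGS21}. Hard instances with matching moments are standard in statistics \cite{CL11} and were used for spectral densities in \cite{JMSS23}. Our inequality for adaptive algorithms, Lemma~\ref{lem:adaptive}, is a version for restricted set families of the Fourier growth bounds for decision trees \cite{Tal20,SSW21}. Proving such bounds by induction on martingales is an idea of Girish, Tal and Wu \cite{GTW21}. Finally, Chakrabarti et al.\ \cite{CHKO26} prove a nearly quartic quantum advantage for sampling from solutions of linear systems, in the sampling and query model.

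\section{Technical Overview}

We state the results here and outline the main arguments. We write $\A_S$ for the principal submatrix on $S$, $\|\A\|_\infty$ for the largest magnitude of an entry, and $\|\A\|_*=\sum_i|\lambda_i|$ for the nuclear norm. Lower bounds count the worst-case number of entries read by a randomized, possibly adaptive algorithm that succeeds with probability at least $2/3$. Throughout, $n$ is sufficiently large in terms of any parameter described as fixed.

\subsection{Extrapolating From a Random Submatrix}

\begin{algorithm}[t]
\caption{Spectrum Approximation by Extrapolation}\label{alg:main}
\begin{algorithmic}[1]
\State {\bfseries Input:} Symmetric $\A\in\R^{n\times n}$ and accuracy $\epsilon$.
\State Set $k=\lceil C_1/\epsilon\rceil$ and $p=C_1n^{-1/(4k)}$, where $C_1$ is a large absolute constant.
\State Draw independent uniform $U_1,\dots,U_n\in[0,1]$ and a uniform $\bv g\in\{\pm1\}^n$.
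\State For $l=0,\dots,k$, let $t_l=lp/k$ and $S_l=\{i:U_i<t_l\}$. Read $\A_{S_k}$.
\State With $w_l=\prod_{l'\ne l}\frac{1-t_{l'}}{t_l-t_{l'}}$, compute for $j=1,\dots,k$
\[
\hat m_j=\frac1n\sum_{l=0}^k w_l\;\bv g_{S_l}^T(\A_{S_l})^j\,\bv g_{S_l}.
\]
\State {\bfseries Return:} The eigenvalues fitted to $\hat m_1,\dots,\hat m_k$ by Lemma~\ref{lem:fit}.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that the following holds for every symmetric $\A\in\R^{n\times n}$ and every $C/\log n\le\epsilon<1$. Algorithm~\ref{alg:main} reads a uniformly random principal submatrix of expected order $O(n^{1-c\epsilon})$ and runs in expected time $O(\epsilon^{-2}n^{2-2c\epsilon})$. With probability at least $1-n^{-1/4}$, its output satisfies
\[
\frac1n\sum_{i=1}^n|\lambda_i-\tilde\lambda_i|\le\epsilon\|\A\|_2 .
\]
\end{theorem}

\paragraph{Proof Sketch.}
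Let $\|\A\|_2=1$. The first $k=O(1/\epsilon)$ moments, known to accuracy $2^{-O(k)}$, determine the spectral density to error $\epsilon$. By interlacing, adding one index to $S$ changes $\tr(\A_S)^j$ by at most $2$, whatever the entries of $\A$ are. So each normalized moment has standard deviation $O(n^{-1/2})$. Extrapolating a polynomial of degree $k$ from $[0,p]$ to $1$ multiplies this by $O(1/p)^k$, which allows $p=n^{-\Omega(1/k)}$.

\subsection{Lower Bounds Against Adaptive Algorithms}

Eigenvalue estimates give $\frac1n\|\A\|_*$ to within $\err(\tilde\lambda)$. The next theorem therefore shows that the exponent in Theorem~\ref{thm:main} is optimal up to the value of $c$.

\begin{theorem}\label{thm:lower}
There are absolute constants $\epsilon_0,C>0$ such that the following holds for $1/\log n\le\epsilon\le\epsilon_0$. Estimating $\frac1n\|\A\|_*$ to additive error $\epsilon$, for symmetric $\A$ with $\|\A\|_2\le1$, requires reading $\Omega(\epsilon^4n^{2-C\epsilon}/\log^4n)$ entries.
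\end{theorem}

\paragraph{Proof Sketch.}
The hard matrix is a sum of $\Theta(n)$ spikes $\beta_a\bv x_a\bv x_a^T/n$, with random sign vectors $\bv x_a$, plus a little entrywise noise. The strengths $\beta_a$ come from one of two laws whose first $k-1$ moments agree. We switch the law of one spike at a time, so we must show that a single switch changes the acceptance probability by much less than $1/n$.

With the other spikes fixed, the acceptance probability is a polynomial in the strength of the remaining one. Its terms of degree below $k$ cancel between the two laws. Its coefficient of degree $\ell$ is controlled by a signed count of the $\ell$-edge subgraphs of the query graph in which all degrees are even. A graph with $q$ edges has at most $(2q)^{\ell/2}$ of these. If the queries were fixed in advance, the signed count would exhibit square-root cancellation, and the coefficient would be about $(q^{1/4}/\sqrt n)^\ell$. An adaptive algorithm can try to complete only those subgraphs whose signs are favorable. Lemma~\ref{lem:adaptive} shows that this gains at most a factor $O(\log n)^\ell$, for every $\ell$. Summing over the spikes, the total advantage is roughly $n(q^{1/4}/\sqrt n)^k$, which forces $q\gtrsim n^{2-4/k}$.

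This calculation gives the right exponent when no entry is large.

\begin{theorem}\label{thm:moments}
Fix $k\ge3$ and a sufficiently small $\epsilon=\epsilon(k)>0$. Over symmetric matrices with $\|\A\|_2\le1$ and $\|\A\|_\infty\le(\log n)/\sqrt n$, the query complexity of estimating $\frac1n\tr\A^k$ to additive error $\epsilon$ is $\tilde\Theta(n^{2-4/k})$. The upper bound is attained by a uniformly random principal submatrix.
\end{theorem}

\subsection{Error at the Scale of a Typical Eigenvalue}

A few outlying eigenvalues can make $\|\A\|_2$ much larger than all the others. We can first remove them by column sampling, in the spirit of the Nystr\"om methods of \cite{BMR26}, and then apply Theorem~\ref{thm:main} to what remains.

\begin{theorem}\label{thm:frob}
\begin{enumerate}
\item Fix $\epsilon\in(0,1)$. There is a non-adaptive algorithm that, given a symmetric $\A$ and a number $F\ge\|\A\|_F$, reads $O\big(\frac{n(\log\log n)^2}{\epsilon^4\log n}\big)$ uniformly random columns in expectation and achieves $\err(\tilde\lambda)\le\epsilon F/\sqrt n$ with probability $1-o(1)$.
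\item For some absolute constant $\epsilon_1>0$, estimating the energy of an $n$-vertex graph to additive error $\epsilon_1n^{3/2}$ requires reading $\Omega(n^2/\log^8n)$ entries of its adjacency matrix.
\end{enumerate}
\end{theorem}

For a graph we may take $F=n$, so the two parts match up to the power of $\log n$. The first part bounds only the number of entries read, and not the running time.

\begin{corollary}\label{cor:quantum}
For fixed $\epsilon\le\epsilon_1$, the energy of a graph can be estimated to additive error $\epsilon n^{3/2}$ with $O(\sqrt n)$ quantum queries to its adjacency matrix, while randomized algorithms need $\Omega(n^2/\log^8n)$.
\end{corollary}

For comparison, no graph property in this model admits more than a sixth-power speedup \cite{BCGKPW20}.

\subsection{Entrywise Computation of Eigenvectors and Matrix Functions}

Even $\A\bv b$ cannot in general be approximated in Euclidean norm from $o(n^2)$ entries. For a random sign matrix and a flat vector $\bv b$, nearly all of the product comes from the unread entries. What can be approximated is its inner product with any fixed vector.

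\begin{theorem}\label{thm:poly}
Let $\A$ be symmetric with $\|\A\|_2\le1$, let $\bv b$ be a unit vector, and let $\gamma\in(0,1/2)$ and $k\geq1$. Let $f$ be a polynomial of degree at most $k$ with $|f|\le1$ on $[-1,1]$. In expectation, Algorithm~\ref{alg:poly} reads $O(kn^{1-\gamma/k})$ columns and takes $O(kn^{2-\gamma/k})$ time. Its output $\bv y$ satisfies, for every fixed unit vector $\bv w$ and every $t>0$,
\[
\Pr\big[\,|\langle\bv w,\bv y-f(\A)\bv b\rangle|>t\,n^{\gamma-1/2}\,\big]\le2e^{-t^2}.
\]
\end{theorem}

\begin{corollary}\label{cor:eigvec}
Fix $\epsilon,\zeta,\gamma\in(0,1/2)$. Given a symmetric $\A$ with $\|\A\|_2\le1$ and a unit vector $\bv b$, one can compute in expected time $n^{2-\Omega(\gamma\epsilon\zeta)}$ a list of pairs $(\tilde\lambda,\bv y)$ such that, with probability $1-o(1)$:
\begin{enumerate}
\item For each pair there is a polynomial $g$ such that $\bv v=g(\A)\bv b$ satisfies $\frac12\le\|\bv v\|_2\le2$,
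\[
\|\A\bv v-\tilde\lambda\bv v\|_2\le\epsilon,\qquad\text{and}\qquad\|\bv y-\bv v\|_\infty=O\big(n^{\gamma-1/2}\sqrt{\log n}\big).
\]
\item Every eigenvalue that has a unit eigenvector $\bv u$ with $|\langle\bv u,\bv b\rangle|\ge\zeta$ is within $\epsilon$ of some $\tilde\lambda$.
\end{enumerate}
\end{corollary}

The residual here is relative to $\|\A\|_2$, where in \cite{BMR26} it is relative to $n\|\A\|_\infty$ or $\|\A\|_F$. In exchange we need a starting vector, and we resolve only those entries of $\bv v$ that are well above $n^{-1/2}$.

\begin{corollary}\label{cor:linear}
For every sufficiently small fixed $\epsilon>0$ there are $c',C',\kappa_0>0$ such that the following holds for each fixed $\kappa\ge\kappa_0$. Given $\frac1\kappa\I\preceq\bv B\preceq\I$ and a unit vector $\bv b$, all coordinates of $\bv B^{-1}\bv b$ can be estimated to additive error $\epsilon\kappa$, with probability $1-o(1)$, in expected time $n^{2-c'/\sqrt\kappa}$. Estimating even one given coordinate to this error requires reading $n^{2-C'/\sqrt\kappa}$ entries.
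\end{corollary}

We leave open the constant in the exponent of Theorems~\ref{thm:main} and~\ref{thm:lower}, and the power of $\log n$ in Theorem~\ref{thm:frob}.

\paragraph{Roadmap.}
Section~\ref{sec:prelim} lists the results we import. Section~\ref{sec:upper} proves the upper bounds of Theorems~\ref{thm:main}, \ref{thm:moments} and~\ref{thm:frob}. Section~\ref{sec:lower} proves the corresponding lower bounds. Section~\ref{sec:quantum} gives the quantum algorithm, and Section~\ref{sec:vectors} treats eigenvectors and linear systems.

\section{Preliminaries}\label{sec:prelim}

Arithmetic and rounding of real numbers have unit cost, and $\log$ is the natural logarithm. For a probability measure $\nu$ on $\R$, let $m_j(\nu)=\int x^j\,d\nu$. The spectral density of $\A$ is $\mu_\A=\frac1n\sum_i\delta_{\lambda_i}$. The Wasserstein distance $W_1$ between two measures is the $L^1$ distance between their quantile functions. We use the Lidskii--Mirsky inequality $\sum_i|\lambda_i(\A)-\lambda_i(\bv B)|\le\|\A-\bv B\|_*$.

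\subsection{Moments and Wasserstein Distance}

\begin{implemma}[Proposition 1 of \cite{KV17}]\label{imp:kv}
There is an absolute constant $C_0$ such that, for all probability measures $\mu,\nu$ on $[-1,1]$ and all $k\ge1$,
\[
W_1(\mu,\nu)\le\frac{C_0}{k}+C_0\,3^k\Big(\sum_{j=1}^k\big(m_j(\mu)-m_j(\nu)\big)^2\Big)^{1/2}.
\]
\end{implemma}

\subsection{Random Matrices and Martingales}

\begin{implemma}[Matrix Chernoff bound \cite{Tro12}]\label{imp:chernoff}
Let $\bv Z_i$ be finitely many independent positive semidefinite $n\times n$ matrices with $\|\bv Z_i\|_2\le R$ and $\sum_i\E\bv Z_i=\I$. Then $\sum_i\bv Z_i\succeq\frac12\I$ with probability at least $1-ne^{-1/(8R)}$.
\end{implemma}

\begin{implemma}[\cite{BY93} and Corollary 4.4.8 of \cite{Ver18}]\label{imp:rmt}
\begin{enumerate}
\item Fix $\alpha\in(0,1)$ and let $\bv X$ be a uniformly random $n\times\lfloor\alpha n\rfloor$ sign matrix. The extreme singular values of $\bv X/\sqrt n$ converge in probability to $1\pm\sqrt\alpha$.
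\item Let $\bv E$ be a symmetric $n\times n$ matrix whose entries on and above the diagonal are independent and satisfy $\E e^{u\bv E_{ij}}\le e^{u^2s^2/2}$ for all real $u$. Then $\|\bv E\|_2=O(s\sqrt n)$ with probability at least $1-4e^{-n}$.
\end{enumerate}
\end{implemma}

\begin{implemma}[Burkholder's inequality \cite{Bur88}, combined with Doob's]\label{imp:burk}
For a real martingale $X_0=0,X_1,\dots,X_N$ and $d\ge2$,
\[
\Big\|\max_t|X_t|\Big\|_{L^d}\le d\,\Big\|\Big(\sum_t(X_t-X_{t-1})^2\Big)^{1/2}\Big\|_{L^d}.
\]
\end{implemma}

\section{Algorithms Based on Random Submatrices}\label{sec:upper}

\subsection{Estimating Moments by Extrapolation}

\begin{lemma}\label{lem:extrap}
For any $p\in(0,1]$ and $1\le j\le k$, the estimate $\hat m_j$ of Algorithm~\ref{alg:main} has mean $m_j(\mu_\A)$ and standard deviation at most $(2e/p)^k\sqrt{3/n}\,\|\A\|_2^j$.
\end{lemma}
\begin{proof}
By homogeneity assume $\|\A\|_2=1$. Let $S$ contain each index independently with probability $t$, and put $Y(t)=\frac1n\bv g_S^T(\A_S)^j\bv g_S$. Then
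\[
\E Y(t)=\frac1n\sum_{i_1,\dots,i_j}\A_{i_1i_2}\A_{i_2i_3}\cdots\A_{i_ji_1}\;t^{|\{i_1,\dots,i_j\}|}.
\]
This is a polynomial of degree at most $k$ in $t$ whose value at $1$ is $m_j(\mu_\A)$. The $w_l$ are the Lagrange weights for evaluation at $1$, so $\hat m_j=\sum_lw_lY(t_l)$ is unbiased.

Next we bound $\Var Y(t)$. Given $S$, the variance over $\bv g$ is at most $2\|(\A_S)^j\|_F^2/n^2\le2/n$. The conditional mean is $\frac1n\tr(\A_S)^j$, and
\[
\tr(\A_S)^j=\int_0^1jx^{j-1}\,\#\{i:\lambda_i(\A_S)>x\}\,dx-\int_{-1}^0jx^{j-1}\,\#\{i:\lambda_i(\A_S)<x\}\,dx .
\]
By Cauchy interlacing, adding an index to $S$ changes each count by at most $1$, and hence the trace by at most $2$. A function of $n$ independent bits with this property has variance at most $n$, by the Efron--Stein inequality. So $\Var Y(t)\le3/n$. Finally,
\[
\sum_{l=0}^k|w_l|\le\sum_{l=0}^k\frac{(k/p)^k}{l!\,(k-l)!}=\frac{(2k/p)^k}{k!}\le\Big(\frac{2e}p\Big)^k,
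\]
and the triangle inequality in $L^2$ gives the claim.
\end{proof}

\subsection{Recovering the Eigenvalues}

The norm $\|\A\|_2$ cannot be estimated in sublinear time, so the fitting step must work without it.

\begin{lemma}\label{lem:fit}
There is a procedure that takes $\hat m_1,\dots,\hat m_k$ and outputs $\tilde\lambda_1\ge\dots\ge\tilde\lambda_n$ in time $2^{O(k)}+O(n)$. If $|\hat m_j-m_j(\mu_\A)|\le6^{-k}\|\A\|_2^j$ for all $j\le k$, then $\err(\tilde\lambda)=O(\|\A\|_2/k)$.
\end{lemma}
\begin{proof}
Let $\eta=6^{-k}$ and $L_0=\max_j(|\hat m_j|/2)^{1/j}$. If $L_0=0$, set $\tilde\mu=\delta_0$. Otherwise try $L=L_0,2L_0,4L_0,\dots$ in turn. For each $L$, round $\hat m_j/L^j$ to the nearest multiple $a_j$ of $\eta$. Search by linear programming for a probability measure $\nu$, supported on the multiples of $\eta/k$ in $[-1,1]$, with $|m_j(\nu)-a_j|\le3\eta$ for all $j\le k$. At the first success, let $\tilde\mu$ be $\nu$ dilated by $L$.

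Once $L\ge L_0/\eta$ we have $|\hat m_j|/L^j\le2\eta$, so $\delta_0$ is feasible. There are thus $O(k)$ linear programs, each of bit size $2^{O(k)}$.

Now assume the hypothesis, which gives $L_0\le\|\A\|_2$. Every $L\ge\|\A\|_2$ is feasible, because rounding the eigenvalues of $\A/L$ to the grid moves each of the first $k$ moments by at most $\eta$. So the search stops with $L\le2\|\A\|_2$. In all cases $\tilde\mu$ and $\mu_\A$ are supported in $[-2\|\A\|_2,2\|\A\|_2]$, and their $j$th moments differ by at most $5\eta(2\|\A\|_2)^j$. Imported Lemma~\ref{imp:kv} gives
\[
W_1(\tilde\mu,\mu_\A)\le2C_0\|\A\|_2\big(1/k+5\sqrt k\,2^{-k}\big)=O(\|\A\|_2/k).
\]
Output the quantiles of $\tilde\mu$ at the levels $(i-\frac12)/n$, in decreasing order. Among uniform measures on $n$ points, this one is closest to $\tilde\mu$ in $W_1$. Since $\mu_\A$ is such a measure, $\err(\tilde\lambda)\le2W_1(\tilde\mu,\mu_\A)$.
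\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $C_1\ge12e$, $C=8C_1\log C_1$ and $c=1/(8C_1)$. Since $k\le2C_1/\epsilon$, we have $n\ge C_1^{4k}$, so $p\le1$, and $pn\le C_1n^{1-c\epsilon}$. By Lemma~\ref{lem:extrap}, $\hat m_j$ has standard deviation at most $\sqrt3\,n^{-1/4}6^{-k}\|\A\|_2^j$. By Chebyshev's inequality, the hypothesis of Lemma~\ref{lem:fit} fails with probability at most $3k/\sqrt n\le n^{-1/4}$. When it holds, the error is at most $\epsilon\|\A\|_2$, provided $C_1$ is large enough.

Computing the $\hat m_j$ takes $k^2$ matrix-vector products with submatrices of $\A_{S_k}$, at expected cost $O(k^2p^2n^2)$. The fitting step takes $O(n)$ time for large enough $C_1$, because $n\ge C_1^{4k}$.
\end{proof}

\subsection{Matrices With No Large Entries}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:moments}]
Let $\bv D_1,\dots,\bv D_k$ be diagonal matrices whose diagonal entries are all independent, equal to $1/p$ with probability $p$ and to $0$ otherwise. Then $Z=\tr(\bv D_1\A\cdots\bv D_k\A)$ has mean $\tr\A^k$, and it depends only on a principal submatrix of expected order at most $kpn$.

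Let $\bv T_a$ be the matrix of squared entries of $\A^a$. Its row sums are at most $1$. Expand $Z$ in the entries of the matrices $\bv D_l-\I$, which are independent, centered and of variance at most $1/p$. Distinct monomials are orthogonal, so
\[
\Var Z\le\sum_{\emptyset\ne J\subseteq[k]}p^{-|J|}\tr\big(\bv T_{a_1}\cdots\bv T_{a_{|J|}}\big),
\]
where $a_1,\dots,a_{|J|}$ are the cyclic gaps between the elements of $J$. If some gap equals $1$, the trace is at most $\log^2n$: the entries of $\bv T_1$ are at most $(\log^2n)/n$, and those of the remaining product sum to at most $n$. Otherwise $|J|\le k/2$ and the trace is at most $n$. Hence
\[
\Var Z\le2^k\big(p^{-k}\log^2n+p^{-k/2}n\big).
\]
This is at most $\epsilon^2n^2/10$ when $p$ is a large constant times $((\log n)/n)^{2/k}$. With probability $1-o(1)$, the submatrix then has $\tilde O(n^{2-4/k})$ entries, and we abort if it has more.
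\end{proof}

\subsection{Removing the Outlying Eigenvalues by Column Sampling}

\begin{proof}[Proof of Theorem~\ref{thm:frob}, part 1]
Scale so that $F=\sqrt n$. Call a column $\bv a_i$ \emph{light} if $\|\bv a_i\|_2\le1/\epsilon$, and let $\bv D$ be the diagonal projection onto the light indices. At most $\epsilon^2n$ columns are not light. With $c$ from Theorem~\ref{thm:main}, set
\[
K=\frac{c\,\epsilon\log n}{\log\log n},\qquad p_0=\frac{16\log n}{\epsilon^2K^2}=O\Big(\frac{(\log\log n)^2}{\epsilon^4\log n}\Big).
\]
Sample each column independently with probability $p_0$. Let $S$ be the set of sampled light indices, and let $\bv P$ be the orthogonal projection onto the span of their columns. Since $p_0\to0$, we have $|S|\le\epsilon^2n$ with probability $1-o(1)$.

The matrix $K^2\I+p_0^{-1}\sum_{i\in S}\bv a_i\bv a_i^T$ has mean $\bv H=K^2\I+\A\bv D\A$. Multiply it on both sides by $\bv H^{-1/2}$, and split the deterministic term into many equal summands. Imported Lemma~\ref{imp:chernoff} applies with $R=1/(p_0\epsilon^2K^2)$ and shows that, with probability at least $1-1/n$,
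\[
K^2\I+p_0^{-1}\sum_{i\in S}\bv a_i\bv a_i^T\succeq\tfrac12\big(K^2\I+\A\bv D\A\big).
\]
Evaluating both sides on vectors in the kernel of $\bv P$ gives $\|(\I-\bv P)\A\bv D\|_2\le K$.

Let $\bv B$ be the symmetric part of $\bv D(\I-\bv P)\A\bv D$. Then $\|\bv B\|_2\le K$ and $\|\bv B\|_F\le\sqrt n$. The matrices $\A-\bv D\A\bv D$ and $\bv D\A\bv D-\bv B$ each have rank at most $2\epsilon^2n$. Therefore
\[
\tfrac1n\|\A-\bv B\|_*\le\tfrac1n\sqrt{4\epsilon^2n}\;\|\A-\bv B\|_F\le4\epsilon .
\]
The entry $\bv B_{ij}$ is determined by $\bv P$, $\bv a_i$ and $\bv a_j$. So we can run Algorithm~\ref{alg:main} on $\bv B$ with accuracy $\epsilon/K$ by reading $O(n^{1-c\epsilon/K})=O(n/\log n)$ further random columns of $\A$. The total error is at most $5\epsilon$. Replacing $\epsilon$ by $\epsilon/5$ completes the proof.
\end{proof}

\section{Lower Bounds for Spectrum Approximation}\label{sec:lower}

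\subsection{Square-Root Cancellation Under Adaptive Queries}

\begin{lemma}\label{lem:adaptive}
Let $\phi_1,\dots,\phi_N$, with $N\ge3$, be independent centered random variables with $|\phi_z|\le1$. Let $Q\subseteq[N]$ be the set of variables read by a deterministic decision tree. Let $\F$ be a family of $\ell$-element subsets of $[N]$, and suppose that $Q$ always contains at most $K$ members of $\F$. Then
\[
\E\,\Big|\sum_{H\in\F,\ H\subseteq Q}\ \prod_{z\in H}\phi_z\Big|\le\big(6\log_2(N+1)\big)^\ell\sqrt K .
\]
\end{lemma}
\begin{proof}
Extend the tree so that it reads every variable exactly once, in the order $z_1,\dots,z_N$. The index $z_t$ is determined by the first $t-1$ answers. For any family $\mathcal G$, let $K_t(\mathcal G)$ be the number of its members contained in $\{z_1,\dots,z_t\}$, and let $X_t(\mathcal G)$ be the sum of $\prod_{z\in H}\phi_z$ over those members $H$. Define
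\[
Z(\mathcal G)=\max_{0\le t\le N}\frac{|X_t(\mathcal G)|}{\sqrt{K_t(\mathcal G)}},
\]
with $0/0=0$, and put $d=\log_2(N+1)$. We prove by induction on $\ell$ that $\|Z(\F)\|_{L^d}\le(6d)^\ell$ for every family $\F$ of $\ell$-element sets. This suffices, since the sum in the statement is at most $Z(\F)\sqrt K$ in magnitude.

For $\ell=0$ we have $Z(\F)\le1$. For $\ell\ge1$, let $\F_z=\{H\setminus\{z\}:z\in H\in\F\}$, and abbreviate $X_t=X_t(\F)$ and $K_t=K_t(\F)$. Then
\[
X_t-X_{t-1}=\phi_{z_t}X_{t-1}(\F_{z_t}),\qquad K_t-K_{t-1}=K_{t-1}(\F_{z_t}).
\]
So $X_t$ is a martingale, while $K_t$ is nondecreasing and is determined by the first $t-1$ answers. With $Y=\max_{z\in[N]}Z(\F_z)$, we have the pointwise bound
\begin{equation}\label{eq:increment}
(X_t-X_{t-1})^2\le Y^2\,(K_t-K_{t-1}).
\end{equation}
For $j=0,\dots,N$, define
\[
X^{(j)}_t=\sum_{s\le t}\bv 1[K_s\le2^j]\,(X_s-X_{s-1}).
\]
The indicators are predictable, so this is a martingale. By \eqref{eq:increment}, its squared increments sum to at most $2^jY^2$. Imported Lemma~\ref{imp:burk} shows that $V_j=2^{-j/2}\max_t|X^{(j)}_t|$ satisfies $\|V_j\|_{L^d}\le d\,\|Y\|_{L^d}$.

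Whenever $K_t\ge1$, there is a $j\in\{0,\dots,N\}$ with $2^{j-1}<K_t\le2^j$, and for this $j$ we have $X_t=X_t^{(j)}$. Hence $Z(\F)\le\sqrt2\max_jV_j$. Taking a maximum of at most $N+1$ random variables costs a factor of at most $(N+1)^{1/d}=2$ in $L^d$. Using this once for $j$ and once for $z$,
\[
\|Z(\F)\|_{L^d}\le2\sqrt2\,d\,\|Y\|_{L^d}\le4\sqrt2\,d\,\max_z\|Z(\F_z)\|_{L^d}\le(6d)^\ell.\qedhere
\]
\end{proof}

We apply the lemma to the following family. A set of edges in a multigraph is \emph{even} if it meets every vertex an even number of times.

\begin{lemma}\label{lem:even}
Consider a loopless multigraph in which at most $q$ pairs of vertices are adjacent, each through at most $M$ parallel edges. It has at most $(M\sqrt{2q})^\ell$ even sets of $\ell$ edges.
\end{lemma}
\begin{proof}
The adjacency matrix $\bv W$ has $\|\bv W\|_F\le w:=M\sqrt{2q}$. For $j\ge2$, the number of cycles of length $j$ is at most $\tr(\bv W^j)/j\le w^j/j$. Here two parallel edges count as a cycle of length $2$. Every even set is an edge-disjoint union of cycles. So the generating function of the even sets is dominated, coefficient by coefficient, by
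\[
\prod_{\text{cycles }\Gamma}\big(1+x^{|\Gamma|}\big),\qquad\text{and hence by}\qquad\exp\Big(\sum_{j\ge1}\frac{w^jx^j}j\Big)=\sum_{\ell\ge0}w^\ell x^\ell.\qedhere
\]
\end{proof}

\subsection{The Hard Distributions}

\begin{definition}\label{def:hard}
Let $\nu$ be a probability measure on $[-1,1]$, let $0<\alpha\le1/16$, and let $n^{-1/4}\le\sigma\le1$. Put $n'=\lfloor\alpha n\rfloor$ and $M=\lceil n/\sigma^2\rceil$. Draw $\beta_1,\dots,\beta_{n'}\sim\nu$ and uniform $\bv x_1,\dots,\bv x_{n'}\in\{\pm1\}^n$, all independent, and let
\[
\A_0=\frac1n\sum_{a=1}^{n'}\beta_a\bv x_a\bv x_a^T .
\]
For each pair $i<j$, independently draw $M$ independent signs with mean $(\A_0)_{ij}$, and let $\A_{ij}=\A_{ji}$ be their average. Set every diagonal entry of $\A$ to $n'm_1(\nu)/n$. We denote the law of $\A$ by $\D(\nu,\alpha,\sigma)$.
\end{definition}

\begin{lemma}\label{lem:structure}
Fix $\alpha$, and let $\bv\Lambda=\mathrm{diag}(\beta_1,\dots,\beta_{n'})$. With probability $1-o(1)$, uniformly in $\nu$ and $\sigma$,
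\[
\A_0=\bv V(\I+\bv\Delta)\bv\Lambda(\I+\bv\Delta)\bv V^T\qquad\text{and}\qquad\|\A-\A_0\|_2\le C_2\sigma,
\]
where $\bv V$ has orthonormal columns, $\bv\Delta$ is symmetric with $\|\bv\Delta\|_2\le2\sqrt\alpha$, and $C_2$ is an absolute constant.
\end{lemma}
\begin{proof}
Let $\bv X$ have columns $\bv x_a$, and take the polar decomposition $\bv X/\sqrt n=\bv V(\I+\bv\Delta)$. The first part of Imported Lemma~\ref{imp:rmt} bounds $\bv\Delta$. Given $\A_0$, the off-diagonal part of $\A-\A_0$ satisfies the hypothesis of the second part with $s=M^{-1/2}\le\sigma/\sqrt n$, by Hoeffding's lemma. The diagonal part is $\frac1n\sum_a(m_1(\nu)-\beta_a)\,\I$. By Chebyshev's inequality, its norm exceeds $n^{-1/4}$ with probability at most $n^{-1/2}$.
\end{proof}

All of our lower bounds follow from the next lemma.

\begin{lemma}\label{lem:indist}
Let $k\ge2$, and suppose that $m_j(\nu_0)=m_j(\nu_1)$ for all $j<k$. Suppose a randomized algorithm reads at most $q$ entries, and its acceptance probabilities under $\D(\nu_0,\alpha,\sigma)$ and $\D(\nu_1,\alpha,\sigma)$ differ by at least $1/4$. Then
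\[
q=\Omega\big(\sigma^4n^{2-4/k}/\log^4n\big),
\]
with an absolute implied constant.
\end{lemma}
\begin{proof}
By averaging, we may assume that the algorithm is deterministic. The diagonal is the same constant under both laws. When the algorithm reads an off-diagonal entry, we reveal all $M$ signs behind it. It thus becomes a decision tree on $N=M\binom n2\le n^4$ signs $y_z$. We view each $z$ as an edge of a multigraph on $[n]$, with endpoints $i(z)$ and $j(z)$.

\smallskip\noindent\textbf{Switching one spike.}
Pass from one law to the other in $n'$ steps, changing the law of $\beta_a$ from $\nu_0$ to $\nu_1$ at step $a$. Consider one step and condition on all the other spikes. Write $\beta=\beta_a$ and $\bv x=\bv x_a$. Then $y_z$ has mean $\theta_z+\beta x_{i(z)}x_{j(z)}/n$, where $\theta_z$ is fixed and $|\theta_z|\le1/16$.

Let $\E_\theta$ denote expectation over independent signs with means $\theta_z$, and put $\phi_z=y_z/(1+\theta_zy_z)$. Then $\E_\theta\phi_z=0$ and $|\phi_z|\le2$. Shifting the mean of $y_z$ from $\theta_z$ to $\theta_z+u$ has likelihood ratio $1+u\phi_z$. Let $Q$ be the set of signs read, and let $\chi\in\{0,1\}$ indicate acceptance. The acceptance probability given $\beta$ is
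\[
\E_{\bv x}\E_\theta\Big[\chi\prod_{z\in Q}\Big(1+\frac\beta n\,x_{i(z)}x_{j(z)}\phi_z\Big)\Big]=\sum_{\ell\ge0}c_\ell\beta^\ell,
\qquad
c_\ell=n^{-\ell}\,\E_\theta\Big[\chi\sum_{\substack{H\subseteq Q,\ |H|=\ell\\ H\text{ even}}}\ \prod_{z\in H}\phi_z\Big].
\]
Here we used that $\E_{\bv x}\prod_{z\in H}x_{i(z)}x_{j(z)}$ equals $1$ if $H$ is even and $0$ otherwise.

\smallskip\noindent\textbf{Bounding the coefficients.}
Apply Lemma~\ref{lem:adaptive} to the variables $\phi_z/2$ and the family of even sets of size $\ell$. By Lemma~\ref{lem:even} we may take $K=(M\sqrt{2q})^\ell$. This gives $|c_\ell|\le\rho^\ell$, where
\[
\rho=\frac{12\log_2(N+1)\,\sqrt M\,(2q)^{1/4}}{n}=O\Big(\frac{q^{1/4}\log n}{\sigma\sqrt n}\Big).
\]
Suppose $\rho\le1/2$. The terms with $\ell<k$ have the same expectation under $\nu_0$ and $\nu_1$. So one step changes the acceptance probability by at most $2\sum_{\ell\ge k}\rho^\ell\le4\rho^k$, and all steps together change it by at most $4n'\rho^k\le n\rho^k$. It follows that either $\rho>1/2$ or $n\rho^k\ge1/4$. In both cases $\rho\ge\frac12n^{-1/k}$, which rearranges to the claim.
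\end{proof}

\subsection{Two Laws With Matching Moments}

The next construction samples the Jackson kernel on two interleaved grids.

\begin{lemma}\label{lem:laws}
For every integer $r\ge1$ there are probability measures $\nu_0,\nu_1$ on $[-1,1]$ such that:
\begin{enumerate}
\item Their first $2r$ moments agree, with $m_1=0$ and $m_2\le3/(2r^2)$.
\item The numbers $e_b=r\int|x|\,d\nu_b$ satisfy $e_b\le2$ and $e_1-e_0\ge1/40$.
\item $\nu_0(\{0\})\ge1/3$ and $\nu_1(\{0\})=0$. Every nonzero point of either support has magnitude at least $1/(3r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J(\theta)=(\sin r\theta/\sin\theta)^4$. Since $\sin r\theta/\sin\theta=\sum_{l=0}^{r-1}e^{\mathrm i(r-1-2l)\theta}$, the Fourier coefficients of $J$ are nonnegative. They are supported on even frequencies of magnitude at most $4r-4$, and they sum to $J(0)=r^4$. The constant coefficient is $\hat J(0)=(2r^3+r)/3\in[2r^3/3,r^3]$.

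For $b\in\{0,1\}$, give each of the $6r$ angles $\theta=\pi(2l+b)/(6r)$, $0\le l<6r$, the weight $J(\theta)/(6r\hat J(0))$. Let $\nu_b$ be the image of this measure under $\theta\mapsto\sin\theta$. If $g$ has an absolutely convergent Fourier series, its weighted sum over these angles is
\begin{equation}\label{eq:alias}
\frac1{\hat J(0)}\sum_{t\in\mathbb Z}(-1)^{bt}\,\widehat{Jg}(6rt).
\end{equation}
For $g=\sin^j\theta$ with $0\le j\le2r$, only $t=0$ contributes. So the $\nu_b$ are probability measures with the same first $2r$ moments. The first moment vanishes because $J$ is even. Also $J(\theta)\sin^2\theta\le(\sin r\theta/\sin\theta)^2$, and the right side has mean $r$. Thus $m_2\le r/\hat J(0)$. This proves item 1, and $e_b\le2$ follows by Cauchy--Schwarz.

For $g=|\sin\theta|$ we have $\hat g(s)=-2/(\pi(s^2-1))$ at every even $s\ne0$. Hence $\widehat{Jg}(6rt)<0$ for all $t\ne0$. For $t=\pm1$, only frequencies of $g$ of magnitude at most $10r$ occur, so $\widehat{Jg}(\pm6r)\le-2r^4/(100\pi r^2)$. By \eqref{eq:alias},
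\[
e_1-e_0=-\frac{2r}{\hat J(0)}\sum_{t\text{ odd}}\widehat{Jg}(6rt)\ge\frac{8}{100\pi}\ge\frac1{40}.
\]
Finally, the angles $0$ and $\pi$ occur only for $b=0$, each with weight at least $1/6$. All other angles have $|\sin\theta|\ge\sin(\pi/(6r))\ge1/(3r)$.
\end{proof}

\subsection{Spectral Densities and Moments}

Fix $\alpha$, take $1\le r\le\log n$, and let $\A\sim\D(\nu_b,\alpha,\alpha^2/r)$ with $\nu_b$ from Lemma~\ref{lem:laws}. By Chebyshev's inequality, $\frac rn\|\bv\Lambda\|_*=\alpha e_b+o(1)$ in probability. Multiplying a matrix by $\I+\bv\Delta$ changes its nuclear norm by a factor of $1\pm2\sqrt\alpha$. So Lemma~\ref{lem:structure} shows that, with probability $1-o(1)$,
\begin{equation}\label{eq:nuclear}
\frac rn\|\A_0\|_*=\alpha e_b\pm O(\alpha^{3/2})\qquad\text{and}\qquad r\,\|\A-\A_0\|_2=O(\alpha^2),
\end{equation}
with absolute implied constants.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
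Let $\alpha$ be a sufficiently small absolute constant. Put $\epsilon_0=\alpha/400$ and $r=\lfloor\epsilon_0/\epsilon\rfloor$, so that $1\le r\le\log n$. By \eqref{eq:nuclear} and Lemma~\ref{lem:structure}, with probability $1-o(1)$,
\[
\Big|\frac1n\|\A\|_*-\frac{\alpha e_b}r\Big|\le\frac{\alpha}{400r}\qquad\text{and}\qquad\|\A\|_2\le2 .
\]
Running the assumed algorithm on $\A/2$ gives $\frac1n\|\A\|_*$ to within $2\epsilon\le\alpha/(200r)$. Since $e_1-e_0\ge1/40$, this identifies $b$ with probability at least $2/3-o(1)$. Lemma~\ref{lem:indist}, with $k=2r$ and $\sigma=\alpha^2/r$, gives $q=\Omega(r^{-4}n^{2-2/r}/\log^4n)$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:moments}]
For this proof only, let $\nu_b$ be the law of $\cos(\pi(2l+b)/k)$, with $l$ uniform in $\{0,\dots,k-1\}$. Expanding $\cos^j\theta$ in its Fourier series shows that both laws are centered, that their moments of order below $k$ agree, and that $m_k(\nu_0)-m_k(\nu_1)=2^{2-k}$.

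Let $\A\sim\D(\nu_b,\alpha,\alpha^2)$. By Lemma~\ref{lem:structure}, Weyl's inequality and the law of large numbers, with probability $1-o(1)$,
\[
\tfrac1n\tr\A^k=\alpha\,m_k(\nu_b)\pm O_k(\alpha^{3/2}).
\]
For $\alpha$ small in terms of $k$, the two cases are separated by a constant, and $\|\A\|_2\le2$. The diagonal of $\A$ is zero. By Hoeffding's inequality, all other entries are $O(\sqrt{(\log n)/n})$ with probability $1-o(1)$. So $\A/2$ is a valid input, and Lemma~\ref{lem:indist} gives $q=\Omega(n^{2-4/k}/\log^4n)$.
\end{proof}

\subsection{The Energy of a Graph}

To turn the hard matrix into a graph we round its entries at random. The rounding noise has a much larger nuclear norm than the signal. But its spectral norm is small, so Theorem~\ref{thm:main} lets us estimate its contribution cheaply and subtract it.

\begin{lemma}\label{lem:add}
If $\bv G$ and $\bv L$ are symmetric and $\bv L$ has rank at most $s$, then
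\[
0\le\|\bv G\|_*+\|\bv L\|_*-\|\bv G+\bv L\|_*\le3s\|\bv G\|_2 .
\]
\end{lemma}
\begin{proof}
The first inequality is the triangle inequality. Let $\bv P$ project onto the range of $\bv L$, and let $\bv P'=\I-\bv P$. Deleting the off-diagonal blocks does not increase the nuclear norm, so
\[
\|\bv G+\bv L\|_*\ge\|\bv L+\bv{PGP}\|_*+\|\bv G-\bv{PG}-\bv P'\bv{GP}\|_* .
\]
Each of $\bv{PGP}$, $\bv{PG}$ and $\bv P'\bv{GP}$ has nuclear norm at most $s\|\bv G\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frob}, part 2]
Let $h$ be a large constant, $\alpha=h^{-6}$ and $r=\lfloor\log n\rfloor$. The constants in the terms $O(\alpha)$ below do not depend on $h$. Draw $\A\sim\D(\nu_b,\alpha,\alpha^2/r)$ with $\nu_b$ from Lemma~\ref{lem:laws}. Put $\bv Z=hr\sqrt n\,\A$ and $\bv L=hr\sqrt n\,\A_0$. The diagonal of $\bv Z$ is zero. By \eqref{eq:nuclear}, with probability $1-o(1)$,
\[
n^{-3/2}\|\bv L\|_*=h\alpha e_b\pm O(\alpha),\qquad n^{-3/2}\|\bv Z-\bv L\|_*=O(\alpha).
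\]

\noindent\textbf{Clipping.}
For $i\ne j$, the entry $\bv L_{ij}$ is a sum of independent centered terms of size at most $hr/\sqrt n=o(1)$, with total variance at most $\frac32h^2\alpha$. The difference $\bv Z_{ij}-\bv L_{ij}$ is subgaussian with scale $h\alpha^2$. Hence $\E\bv Z_{ij}^6=O(h^6\alpha^3)=O(\alpha^2)$. Let $\bar{\bv Z}$ be $\bv Z$ with its entries clipped to $[-1,1]$. Then $(\bv Z_{ij}-\bar{\bv Z}_{ij})^2\le\bv Z_{ij}^6$. By Markov's inequality, with probability at least $0.99$,
\[
n^{-3/2}\|\bv Z-\bar{\bv Z}\|_*\le n^{-1}\|\bv Z-\bar{\bv Z}\|_F=O(\alpha).
\]

\noindent\textbf{Rounding.}
Let $\bv Y$ be symmetric with zero diagonal, and let its entries above the diagonal be independent signs with means $\bar{\bv Z}_{ij}$. Put $\bv G=\bv Y-\bar{\bv Z}$. By Imported Lemma~\ref{imp:rmt}, $\|\bv G\|_2=O(\sqrt n)$ with probability $1-o(1)$. We have $\bv Y=\bv G+\bv L+(\bar{\bv Z}-\bv L)$, and $\bv L$ has rank at most $\alpha n$. So Lemma~\ref{lem:add} gives
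\begin{equation}\label{eq:energy}
n^{-3/2}\big(\|\bv Y\|_*-\|\bv G\|_*\big)=h\alpha e_b\pm O(\alpha).
\end{equation}
The graph with adjacency matrix $\frac12(\bv Y+\bv 1\bv 1^T-\I)$ has energy $\frac12\|\bv Y\|_*\pm n$.

\smallskip\noindent\textbf{The reduction.}
An entry of $\bv Y$ and the same entry of $\bv G$ can be generated from one entry of $\A$. Suppose the energy can be estimated to within $\alpha n^{3/2}$ with $q$ queries. Run that algorithm on our graph, and run Algorithm~\ref{alg:main} on $\bv G$ with accuracy $\alpha$. Abort if its sample has more than twice the expected number of indices, an event of probability $o(1)$. We obtain the left side of \eqref{eq:energy} to within $O(\alpha)$ from $q+O(n^{2-2c\alpha})$ entries of $\A$.

For large $h$, this identifies $b$ with probability at least $2/3-0.01-o(1)>5/8$. Lemma~\ref{lem:indist}, with $k=2r$ and $\sigma=\alpha^2/r$, gives $q+O(n^{2-2c\alpha})=\Omega(n^2/\log^8n)$. The theorem follows with $\epsilon_1=\alpha$.
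\end{proof}

\section{Quantum Estimation of Graph Energy}\label{sec:quantum}

The quantum upper bound is a direct use of phase estimation on a block encoding of $\A/n$.

\begin{implemma}[\cite{LC19,GSLW19}]\label{imp:quantum}
Let $\A$ be the adjacency matrix of an $n$-vertex graph, let $T\ge1$, and let $\delta\in(0,1/2)$. There is a quantum algorithm that makes $O(T\log(1/\delta))$ queries to $\A$ and, given as input state an eigenvector with eigenvalue $\lambda$, outputs a number within $n/T$ of $\lambda$ with probability at least $1-\delta$.
\end{implemma}

\begin{proof}[Proof of Corollary~\ref{cor:quantum}]
The lower bound is part 2 of Theorem~\ref{thm:frob}. For the upper bound, run Imported Lemma~\ref{imp:quantum} on the maximally mixed state, with $T=\sqrt n/\epsilon$ and $\delta=\epsilon^2$. This is the same as running it on a uniformly random member of an eigenbasis. From its output $\tilde\lambda$, form $\xi=\min(|\tilde\lambda|/\sqrt n,\,1/\epsilon)$. Since $\frac1n\sum_i\lambda_i^2\le n$, truncation at $1/\epsilon$ changes the mean of $|\lambda_i|/\sqrt n$ by at most $\epsilon$. Therefore $|\E\xi-n^{-3/2}\|\A\|_*|\le3\epsilon$. Averaging $O(\epsilon^{-4})$ copies of $\xi$ and rescaling $\epsilon$ completes the proof.
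\end{proof}

\section{Eigenvectors and Linear Systems}\label{sec:vectors}

\subsection{Applying a Polynomial by Column Sampling}

A Krylov vector may be concentrated on a few unknown coordinates, so here the columns are chosen adaptively. For $h>0$, define the random vector $\Phi_h(\bv x)$ one coordinate at a time, independently. If $|x_i|\ge h$, keep $x_i$. Otherwise replace it by $h\,\mathrm{sign}(x_i)$ with probability $|x_i|/h$, and by $0$ with the remaining probability.

\begin{algorithm}[h]
\caption{Polynomial Iteration With Sampled Columns}\label{alg:poly}
\begin{algorithmic}[1]
\State {\bfseries Input:} Symmetric $\A$ with $\|\A\|_2\le1$, unit vector $\bv b$, polynomial $f(x)=\sum_{j=0}^ka_jx^j$, and $\gamma$.
\State Set $R=n^{\gamma/k}/5$. If $R<2$, compute $f(\A)\bv b$ exactly and return it.
\State Set $\bv y_0=\bv b$. For $j=0,\dots,k-1$, let $h_j=R^{j+1}/\sqrt n$ and $\bv y_{j+1}=\A\,\Phi_{h_j}(\bv y_j)$.
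\State {\bfseries Return:} $\bv y=\sum_{j=0}^ka_j\bv y_j$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
If $R<2$, the exact computation is within the stated cost. Let $R\ge2$, and put $\bv z_j=\Phi_{h_j}(\bv y_j)-\bv y_j$. Given the past, the coordinates of $\bv z_j$ are independent and centered, and each lies in an interval of length $h_j$.

\smallskip\noindent\textbf{Cost.}
We have $\|\bv z_j\|_2\le R^{j+1}$, so $\|\bv y_j\|_2\le2R^j$ by induction. The expected number of nonzero entries of $\Phi_{h_j}(\bv y_j)$ is at most $\|\bv y_j\|_1/h_j\le2n/R$. Only the corresponding columns are read in step $j$.

\smallskip\noindent\textbf{Error.}
By Bernstein's bound on the growth of a polynomial off $[-1,1]$, we have $|f|\le(1+\sqrt2)^k$ on the complex unit circle. Hence $\sum_j|a_j|\le(k+1)(1+\sqrt2)^k\le5^k$. Unrolling the iteration gives
\[
\bv y-f(\A)\bv b=\sum_{l=0}^{k-1}\bv M_l\bv z_l,\qquad\text{where}\quad\bv M_l=\sum_{j>l}a_j\A^{j-l}\quad\text{and}\quad\|\bv M_l\|_2\le5^k .
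\]
So $\langle\bv w,\bv y-f(\A)\bv b\rangle$ is a sum of martingale differences, one for each coordinate of each $\bv z_l$. Their squared ranges sum to at most $25^k\sum_lh_l^2\le\frac43n^{2\gamma-1}$. The Azuma--Hoeffding inequality bounds the probability in the statement by $2e^{-3t^2/2}$.
\end{proof}

\subsection{Eigenvectors}

\begin{proof}[Proof of Corollary~\ref{cor:eigvec}]
Let $d$ be the least odd integer with $d\ge3/(\epsilon\zeta)$. For each multiple $\mu$ of $1/d$ in $[-1,1]$, define
\[
f_\mu(x)=\frac{\sin d\theta}{d\sin\theta},\qquad\text{where }\theta=\arcsin\frac{x-\mu}2 .
\]
This is a polynomial of degree $d-1$ in $x$. On $[-1,1]$ it satisfies $|f_\mu(x)|\le1$ and $|(x-\mu)f_\mu(x)|\le2/d$. If $|x-\mu|\le1/d$, then $d|\theta|\le\pi/4$, and so $f_\mu(x)\ge0.9$.

Apply Theorem~\ref{thm:poly} to $f_\mu$, with $\bv w$ ranging over the standard basis, and to $f_\mu^2$, with $\bv w=\bv b$. Take $t=2\sqrt{\log n}$. With probability $1-o(1)$ we obtain, for all $\mu$, a vector $\bv y_\mu$ and a number $N_\mu$ with
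\[
\|\bv y_\mu-f_\mu(\A)\bv b\|_\infty\le2n^{\gamma-1/2}\sqrt{\log n},\qquad\big|N_\mu-\|f_\mu(\A)\bv b\|_2^2\big|\le\zeta^2/10 .
\]
Output $(\mu,\bv y_\mu/\sqrt{N_\mu})$ whenever $N_\mu\ge\zeta^2/2$. For such $\mu$, the vector $\bv v=f_\mu(\A)\bv b/\sqrt{N_\mu}$ has $\|\bv v\|_2^2\in[0.8,1.2]$ and $\|\A\bv v-\mu\bv v\|_2\le2\sqrt2/(d\zeta)\le\epsilon$. This proves item 1. For item 2, the grid point $\mu$ nearest to the eigenvalue has $\|f_\mu(\A)\bv b\|_2^2\ge0.81\zeta^2$, so it is output.
\end{proof}

\subsection{Linear Systems}

\begin{proof}[Proof of Corollary~\ref{cor:linear}]
\textbf{Upper bound.}
The Chebyshev residual polynomial gives an $f$ of degree $O(\sqrt\kappa\log(1/\epsilon))$ with $|1-xf(x)|\le\epsilon/2$ on $[1/\kappa,1]$. On that interval, $|f(x)-1/x|\le\epsilon\kappa/2$ and $|f|\le2\kappa$. Map the interval affinely onto $[-1,1]$, and apply Theorem~\ref{thm:poly} to $f/(2\kappa)$ with $\gamma=1/4$. With probability $1-o(1)$, the sampling error is $O(\kappa n^{-1/4}\sqrt{\log n})$ in every coordinate.

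\smallskip\noindent\textbf{Lower bound.}
Let $\delta$ be a small absolute constant. Let $r\ge2$ be the largest integer with $6r^2/\delta\le\kappa$, and put $\tau=\delta/r^2$, so that $6\le\kappa\tau\le24$. Let $\nu_b'$ be the image under $x\mapsto x^2$ of the measure $\nu_b$ from Lemma~\ref{lem:laws}. The first $r$ moments of $\nu_0'$ and $\nu_1'$ agree. Draw $\A\sim\D(\nu_b',1/16,\delta\tau)$.

By Lemmas~\ref{lem:structure} and~\ref{lem:laws}, the following hold with probability $1-o(1)$. We have $0\preceq\A_0\preceq\frac94\I$ and $\|\A-\A_0\|_2\le C_2\delta\tau$. The nonzero eigenvalues of $\A_0$ are at least $1/(36r^2)=\tau/(36\delta)$. The fraction of its eigenvalues that are zero is $\frac{15}{16}+\frac1{16}\nu_b(\{0\})+o(1)$. Hence $\bv B=\frac13(\A+\tau\I)$ satisfies $\frac1\kappa\I\preceq\frac\tau6\I\preceq\bv B\preceq\I$, and
\[
\frac1n\sum_{i=1}^n\frac\tau3(\bv B^{-1})_{ii}=\frac1n\sum_{i=1}^n\frac\tau{\lambda_i(\A)+\tau}=\frac{15}{16}+\frac{\nu_b(\{0\})}{16}\pm O(\delta).
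\]
The two cases differ by at least $1/48-O(\delta)$. Each term $\frac\tau3(\bv B^{-1})_{ii}$ lies in $[0,2]$, and the assumed algorithm, run on the $i$th standard basis vector, estimates it to within $8\epsilon$. A constant number of random indices, with a constant number of repetitions for each, therefore identify $b$ with probability at least $0.9$. Lemma~\ref{lem:indist} with $k=r$ gives $q\ge n^{2-5/r}$ for large $n$, and $r=\Theta(\sqrt\kappa)$.
\end{proof}

\end{document}
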